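\documentclass[12pt,leqno]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{Defi}[equation]{Definition}
\newtheorem{ex}[equation]{Example}
\newtheorem{rem}[equation]{Remark}
\def\RR{\mathbb R}\def\HH{\mathbb H}\def\ZZ{\mathbb Z}\def\QQ{\mathbb Q}
\def\Oc{\mathcal O}\def\Fc{\mathcal F}\def\Hc{\mathcal H}
\def\pen{\mathfrak p}\def\sen{\mathfrak s}\def\aen{\mathfrak a}\def\ben{\mathfrak b}
\DeclareMathOperator{\Nm}{Nm}\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\covol}{covol}\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dv}{div}\DeclareMathOperator{\rk}{rk}

\title{Bending in high dimensions without finite covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

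\begin{document}
\maketitle

\begin{abstract}
Infinitesimal conformal deformations of a hyperbolic lattice $\Gamma$ are
measured by $H^1(\Gamma,\RR^{n,1})$. For arithmetic $\Gamma$, the known
general constructions of nonzero classes require a subgroup of finite index.
We prove that for $n\geq110$ no subgroup is needed: the space is nonzero for
every arithmetic lattice of simplest type, and hence for every arithmetic
lattice if $n$ is even. The proof combines an isoperimetric inequality with
Siegel's mass formula.
\end{abstract}

\section*{Introduction}

The hyperbolic metric of a closed manifold $M=\Gamma\backslash\HH^n$,
$n\geq3$, cannot be deformed. The underlying flat conformal structure
sometimes can. Its first order deformations form the space
$H^1(\Gamma,\RR^{n,1})$, and $M$ is called \emph{rigid} if this space is zero.
Rigidity is also the hypothesis of the stability theorem of Andersson and
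Moncrief for hyperbolic cone spacetimes \cite{AM}.

In dimension $3$ there are many rigid manifolds \cite{kapovich,scannell,FP}.
On the other hand, an embedded totally geodesic hypersurface always destroys
rigidity, because one can bend along it \cite{JM}. An arithmetic manifold of
simplest type contains immersed hypersurfaces, which become embedded in finite
covers. So it has non-rigid covers, and the same is true with other
coefficients \cite{millson,BMM}. These results leave open the question about
the manifold itself: \emph{are there rigid arithmetic hyperbolic manifolds, or
at least orbifolds, in arbitrarily high dimension?}

We give a negative answer for all lattices of simplest type. Theorem
\ref{thm:main} says that for $n\geq110$ every such lattice has
$H^1(\Gamma,\RR^{n,1})\neq0$, and similarly for the harmonic polynomials of
any odd degree. The bound does not depend on the number field or on the
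quadratic form, and maximal lattices are included. In even dimensions, and for
non-cocompact lattices in all dimensions $\geq110$, this covers all arithmetic
groups. We do not treat the cocompact lattices in odd dimensions that are
defined by quaternion algebras.

We bend along hypersurfaces that are allowed to cross themselves. The
resulting class may be zero, and the proof consists in controlling this:
\begin{itemize}
\item If the class is zero, then the area of the hypersurface is at least half
the volume of $M$. This holds for any lattice.
\item In high dimensions, Siegel's formula provides hypersurfaces of much
smaller area. The reason is that the volume of the unit sphere $S^{n-1}$ tends
to zero faster than any exponential.
\end{itemize}
For odd $n$ one more step is needed, since $\Gamma$ may contain similitudes of
the quadratic form. It is an argument in the style of Ihara's lemma.

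The closest earlier work that we know concerns Weyl vectors of Lorentzian
lattices. A Weyl vector trivializes the bending class of the mirrors of a
reflection group. Borcherds \cite{borcherds} constructed such vectors from
modular forms, and Barnard \cite{barnard} bounded the dimension of the
elementary $\ZZ$-lattices that have one. Bending along intersecting
hypersurfaces is studied in \cite{monroe}. Non-vanishing of geodesic cycles
without passing to further covers is studied in \cite{neat} for neat subgroups
of certain reflection groups. Comparing the volume of special divisors with
that of the ambient space by Siegel's formula is a familiar method for
orthogonal modular varieties \cite{GHS}.

\section{Rigid and non-rigid lattices}

\paragraph{The classical picture.}
We use the form $\langle x,y\rangle=x_1y_1+\dots+x_ny_n-x_0y_0$ on
$\RR^{n,1}$, $n\geq3$, and the hyperboloid model of $\HH^n$. Let
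$G=O^+(n,1)$ be its isometry group and $G_0$ the identity component of $G$.
The basic non-vanishing result is due to Johnson and Millson \cite{JM}.

\begin{thm}
If a closed hyperbolic manifold $\Gamma\backslash\HH^n$ contains an embedded
two-sided totally geodesic hypersurface, then
$H^1(\Gamma,\RR^{n,1})\neq0$.
\end{thm}

The word ``embedded'' cannot be omitted, at least for orbifolds.

\begin{ex}\label{ex:simplex}
Let $\Gamma$ be generated by the reflections $r_0,\dots,r_n$ in the facets of
a Coxeter simplex of finite volume. Arithmetic examples exist up to $n=9$. A
cocycle sends $r_i$ to the line $\ker(1+r_i)$, so the cocycles form a space of
dimension at most $n+1$. The coboundaries already have dimension $n+1$. Thus
$H^1(\Gamma,\RR^{n,1})=0$.
\end{ex}

We will twice use the following fact \cite[\S4.4]{CG}. Here points count as
totally geodesic subspaces.

\begin{prop}\label{prop:CG}
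A closed subgroup of $G$ that preserves no point at infinity and no proper
totally geodesic subspace is either discrete or contains $G_0$.
\end{prop}

\paragraph{Lattices of simplest type.}
Let $F$ be a totally real field of degree $d$, with discriminant $D$, ring of
integers $\Oc$ and real embeddings $\sigma_1,\dots,\sigma_d$. Let $V$ be an
$F$-space of dimension $n+1$ with a symmetric bilinear form $b$, and put
$q(x)=b(x,x)$. Assume that $b$ has signature $(n,1)$ at $\sigma_1$ and is
positive definite at the other $\sigma_i$. We identify
$V\otimes_{\sigma_1}\RR$ with $\RR^{n,1}$.

A lattice $\Gamma\subset G$ is \emph{arithmetic of simplest type} if, for some
such data and some $\Oc$-lattice $L_0\subset V$, it is commensurable with
$O(L_0)\cap G$. In the dimensions that concern us, every arithmetic lattice is
of this type if $n$ is even or if the lattice is not cocompact \cite{VS}.

Such a $\Gamma$ need not consist of $F$-rational matrices. However, it has a
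normal subgroup $\Gamma'$ of finite index contained in $O(L_0)\cap G_0$. By
the theorems of Borel and Burnside, $\Gamma'$ spans $\operatorname{End}_FV$.
By the Skolem--Noether theorem, every $\gamma\in\Gamma$ is therefore a real
multiple of some $\tilde\gamma\in GL(V)$, unique up to $F^\times$. We call
$\tilde\gamma$ a \emph{lift} of $\gamma$. It satisfies
$q(\tilde\gamma x)=\mu(\tilde\gamma)q(x)$, and the \emph{multiplier}
$\mu(\tilde\gamma)$ is totally positive because of the signatures. We obtain a
homomorphism with finite image
\begin{equation}\label{eq:mu}
\mu:\Gamma\longrightarrow F^\times/F^{\times2}.
\end{equation}

\section{Walls and functions on the light cone}

\paragraph{Wall systems.}
\begin{Defi}
A \emph{wall system} is a function $w$ from the set of hyperplanes of $\HH^n$
to $\ZZ_{\geq0}$ with the following properties. It is invariant under some
lattice $\Gamma$, its support is locally finite, and its \emph{density}
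\[
\rho(w)=\frac1{\vol(P)}\sum_Hw(H)\operatorname{area}(H\cap P)
\]
is finite. Here $P$ is a measurable fundamental domain of $\Gamma$. The
hyperplanes in the support are the \emph{walls}, and the components of the
complement of their union are the \emph{chambers}.
\end{Defi}

The density does not change when $\Gamma$ is replaced by a subgroup of finite
index, and it is additive in $w$. Unfolding and Fermi coordinates give, for
any measurable $f\geq0$,
\begin{equation}\label{eq:unfold}
\frac1{\vol(P)}\int_P\sum_Hw(H)f\bigl(d(x,H)\bigr)\,dx
=\rho(w)\int_\RR f(|t|)\cosh^{n-1}t\,dt.
\end{equation}
In particular $\sum_Hw(H)e^{-n\,d(x,H)}$ is finite for almost all $x$. By the
triangle inequality it is then finite for all $x$.

\paragraph{The bending class.}
Fix an odd integer $\ell\geq1$. Let $\Fc$ be the space of functions on the
future light cone that are homogeneous of degree $\ell$ and integrable on the
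sphere $\xi_0=1$. It is a Banach space on which $G$ acts continuously. The
homogeneous polynomials of degree $\ell$ restrict to a finite-dimensional
submodule $E_\ell\subset\Fc$. It is the module of harmonic polynomials, and it
is irreducible and nontrivial under $G_0$. For instance, $E_1=\RR^{n,1}$.

Let $C$ be a chamber of a wall system $w$. For each wall $H$ let $v_H$ be the
unit normal with $\langle x,v_H\rangle<0$ on $C$. Writing $t_+=\max(t,0)$, put
\begin{equation}\label{eq:phi}
\phi_C(\xi)=\sum_Hw(H)\,\langle\xi,v_H\rangle_+^{\,\ell}.
\end{equation}
For $\ell=1$, support functions of this kind are standard in the theory of
flat spacetimes \cite{barbot,bonsante}.

The series converges in $\Fc$. Indeed, choose coordinates with
$o=(0,\dots,0;1)\in C$. If $r=d(o,H)$, then $v_H=(e\cosh r;\sinh r)$ for a
unit vector $e\in\RR^n$. At $\xi=(\theta;1)$ we have
$\langle\xi,v_H\rangle=(\theta\cdot e)\cosh r-\sinh r\leq e^{-r}$. This
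quantity is positive only on a cap of measure $O(e^{-(n-1)r})$. So the term of
$H$ has norm $O(w(H)e^{-nr})$, which is summable.

Since $\ell$ is odd, $t_+^\ell-(-t)_+^\ell=t^\ell$. Hence for another chamber
$C'$,
\begin{equation}\label{eq:jump}
\phi_C-\phi_{C'}=\sum_{H\text{ separating }C,\,C'}
w(H)\langle\xi,v_H\rangle^\ell\ \in\ E_\ell.
\end{equation}

\begin{Defi}
The \emph{bending class} $[w]\in\Fc/E_\ell$ is the image of $\phi_C$, for any
chamber $C$.
\end{Defi}

Clearly $[w+w']=[w]+[w']$ and $[gw]=g[w]$ for $g\in G$. The next lemma turns
an invariant bending class into a cohomology class. By \eqref{eq:jump}, for
disjoint walls and $\ell=1$ this is the usual bending cocycle, up to sign.

\begin{lem}\label{lem:H1}
For any lattice $\Gamma$, the connecting map
$(\Fc/E_\ell)^\Gamma\to H^1(\Gamma,E_\ell)$ is injective.
\end{lem}

\begin{proof}
It suffices to show that $\Fc^\Gamma=0$. The light cone is the quotient of
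$G_0$ by a closed noncompact subgroup. By Moore's theorem
\cite[Thm.~2.2.6]{zimmer}, $\Gamma\cap G_0$ acts on it ergodically. An
invariant function is therefore constant almost everywhere. Being homogeneous
of degree $\ell>0$, it is zero.
\end{proof}

\begin{lem}\label{lem:dense}
Let $\Delta\subset G$ be a non-discrete subgroup containing a lattice. Then
$(\Fc/E_\ell)^\Delta=0$.
\end{lem}

\begin{proof}
By Proposition \ref{prop:CG}, the closure of $\Delta$ contains $G_0$. So an
invariant class is fixed by $SO(n)$. Averaging, we represent it by an
$SO(n)$-invariant function. Such a function is a multiple of
$\xi_0^\ell\in E_\ell$.
\end{proof}

\section{Sparse walls}

\paragraph{The criterion.}
Example \ref{ex:simplex} shows that a nonzero wall system may have zero class.
For $\ell=1$ the same happens for the mirrors of the even unimodular lattice
$II_{25,1}$, where Conway's Weyl vector \cite{conway} trivializes the cocycle.
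The following proposition shows that this requires many walls.

\begin{prop}\label{prop:sparse}
If $w\neq0$ and $\rho(w)<1/2$, then $[w]\neq0$.
\end{prop}

\begin{proof}
Suppose that $w\neq0$ and $[w]=0$. Let $\Gamma$ be a lattice preserving $w$.
By Selberg's lemma we may take it torsion-free. Put $M=\Gamma\backslash\HH^n$.

For every chamber $C$, the function $\phi_C$ lies in $E_\ell$. It is nonzero,
since all terms of \eqref{eq:phi} are nonnegative and nonzero. Its stabilizer
$S_C\subset G$ therefore does not contain $G_0$. This stabilizer is defined by
polynomial equations, so it has finitely many components. If it is discrete,
it is finite and fixes a point. By Proposition \ref{prop:CG}, in all cases
$S_C$ preserves a point at infinity or a proper totally geodesic subspace.

It follows that there is a smooth $S_C$-invariant vector field $X_C$ on
$\HH^n$ with
\begin{equation}\label{eq:field}
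|X_C|\leq1,\qquad \dv X_C\geq1.
\end{equation}
For a point at infinity, take the unit field directed away from it, whose
divergence is $n-1$. For a subspace of dimension $j\leq n-1$, let $r$ be the
distance to it and take $X_C=\nabla\log\cosh r$. Then $|X_C|=\tanh r$ and
\[
\dv X_C=\cosh^{-2}r+(n-j-1)+j\tanh^2r\ \geq\ 1.
\]

The stabilizer of $C$ in $\Gamma$ is contained in $S_C$. So we can choose
$X_C$ for one chamber in each $\Gamma$-orbit, restrict it to $C$, and
transport it by $\Gamma$. This gives a vector field $X$ on $M\setminus Y$,
where $Y$ is the image of the walls. It satisfies \eqref{eq:field} and is
smooth up to the boundary of each chamber.

Choose compactly supported Lipschitz functions $0\leq\chi_k\uparrow1$ on $M$
with $|\nabla\chi_k|\leq1/k$. Each facet has two sides, so the divergence
theorem gives
\[
\int_M\chi_k\ \leq\ \int_{M\setminus Y}\chi_k\dv X\ \leq\
2\operatorname{area}(Y)+\frac{\vol(M)}k.
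\]
Since $\operatorname{area}(Y)\leq\rho(w)\vol(M)$, letting $k\to\infty$ yields
$\rho(w)\geq1/2$.
\end{proof}

\section{Arithmetic lattices in high dimensions}

\paragraph{Statement of the result.}
\begin{thm}\label{thm:main}
Let $n\geq110$, and let $\Gamma\subset\operatorname{Isom}(\HH^n)$ be an
arithmetic lattice of simplest type. Then
\[
H^1(\Gamma,E_\ell)\neq0\quad\text{for every odd }\ell\geq1.
\]
In particular $H^1(\Gamma,\RR^{n,1})\neq0$. If $n$ is even or $\Gamma$ is not
cocompact, the same holds for every arithmetic lattice $\Gamma$.
\end{thm}

\paragraph{Geometric interpretation.}
For closed $M=\Gamma\backslash\HH^n$, Lafontaine \cite{lafontaine} identified
$H^1(\Gamma,\RR^{n,1})$ with the space of trace-free Codazzi tensors. By
\cite{barbot,bonsante}, every class in this space is the translational part of
the holonomy of a flat globally hyperbolic spacetime with Cauchy hypersurface
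$M$. This gives:

\begin{cor}
Let $M$ be a closed arithmetic hyperbolic manifold of even dimension
$n\geq110$. Then $M$ carries a nonzero trace-free Codazzi tensor, and its flat
conformal structure has a nontrivial infinitesimal deformation. The Lorentz
cone over $M$ has nontrivial deformations through flat spacetimes.
\end{cor}

\begin{rem}
We do not claim that the conformal deformations can be integrated. Some lower
bound on $n$ is necessary in Theorem \ref{thm:main}, by Example
\ref{ex:simplex}. We have not tried to optimize the value $110$.
\end{rem}

\section{Proof of Theorem \ref{thm:main}}

By Lemma \ref{lem:H1}, it suffices to find a $\Gamma$-invariant wall system
with nonzero class. We keep the notation of \S1 and assume $n\geq110$.

\paragraph{Two estimates for the number field.}
We embed $F$ in $\RR^d$ by the $\sigma_i$. A fractional ideal $\aen$ then has
covolume $\sqrt D\Nm\aen$. The proof of the next lemma is a transference
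argument by Poisson summation, as in \cite{banaszczyk}. Part (b) also uses
small representatives of $2$-torsion classes, as in \cite{BSTTTZ}.

\begin{lem}\label{lem:field}
(a) Every fractional ideal $\aen$ contains a totally positive element $m$ with
$\Nm m\leq3^dD\Nm\aen$.

(b) At most $2^{d+1}\sqrt D$ classes in $F^\times/F^{\times2}$ are totally
positive and have even valuation at every prime.
\end{lem}

\begin{proof}
Let $u$ be the density of the sum of three independent variables, each uniform
on $[0,\frac13]$. It is continuous, vanishes outside $(0,1)$, and is at least
$\frac32$ on $[\frac13,\frac23]$. Its Fourier transform satisfies
$|\hat u(y)|\leq h(y)^3$, where $h(y)=\min\bigl(1,3/(\pi|y|)\bigr)$.

Put $t=3(D\Nm\aen)^{1/d}$. We claim that for every $z\in\RR^d$,
\begin{equation}\label{eq:poisson}
0<\sum_{a\in\aen}\prod_{i=1}^du\Bigl(\frac{\sigma_ia-z_i}t\Bigr)
<\frac{2t^d}{\covol\aen}.
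\end{equation}
Let $\aen^*$ be the dual lattice, a fractional ideal of norm
$(D\Nm\aen)^{-1}$. By Poisson summation it is enough to prove that
$\sum\prod_ih(y_i)^3<1$, where $y$ runs over $t\aen^*\setminus\{0\}$.

Every such $y$ has $\prod_i|y_i|\geq3^d$. This has two consequences. First,
$\prod_ih(y_i)\leq\pi^{-d}$. Second, each cube $3k+[-\frac32,\frac32)^d$,
$k\in\ZZ^d$, contains at most one point of $t\aen^*$. Therefore
\[
\sum_y\prod_ih(y_i)^2\leq
\Bigl(1+\frac2{\pi^2}\sum_{j\geq1}\frac1{(j-\frac12)^2}\Bigr)^d=2^d.
\]
The original sum is thus at most $(2/\pi)^d<1$, which proves
\eqref{eq:poisson}.

Taking $z=0$, we find a point of $\aen$ in $(0,t)^d$. This is (a).

For (b), represent a class by a totally positive $a$ with $(a)=\ben^2$. By
Minkowski's theorem there is a nonzero $x\in\ben^{-1}$ with
$|\sigma_ix|\leq D^{1/2d}(\sigma_ia)^{-1/2}$ for all $i$. Then $ax^2$ is an
element of $\Oc$ in the same class, and it lies in $(0,D^{1/d}]^d$. Apply
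\eqref{eq:poisson} with $\aen=\Oc$ and all $z_i=-t/3$. Each integer in that
cube contributes at least $(3/2)^d$ to a sum smaller than
$2\cdot3^d\sqrt D$. This gives (b).
\end{proof}

\paragraph{An adapted lattice.}
Recall that an $\Oc_\pen$-lattice is \emph{modular of scale} $(s)$ if it is
unimodular for the form $s^{-1}b$. Two lattices are \emph{homothetic} if they
differ by a scalar.

\begin{lem}\label{lem:lattice}
There are an $\Oc$-lattice $L\subset V$ and a fractional ideal $\sen$ such
that for every prime $\pen$:
\begin{itemize}
\item[(1)] $L_\pen=U_\pen\perp U'_\pen$, where $U_\pen$ is modular of scale
$\sen_\pen$ and rank at least $(n+1)/2$, and $U'_\pen$ is zero or modular of
scale $\pen\sen_\pen$.
\item[(2)] If $\gamma\in\Gamma$ and $\mu(\gamma)$ has even valuation at
$\pen$, then $\tilde\gamma L_\pen$ is homothetic to $L_\pen$.
\end{itemize}
\end{lem}

\begin{proof}
Let $B_\pen$ be the group of those similitudes $a\tilde\gamma$, with
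$a\in F_\pen^\times$ and $\gamma\in\Gamma$, whose multiplier is a unit at
$\pen$. It contains $\Oc_\pen^\times\Gamma'$ with finite index, so it
preserves a lattice in $V_\pen$. For almost all $\pen$, the lattice
$(L_0)_\pen$ is unimodular and is preserved by $B_\pen$. At these primes we
take $L_\pen=(L_0)_\pen$.

At the other primes we use Watson's reduction. Let $L_\pen$ be maximal among
the $B_\pen$-stable lattices on which $b$ is integral. The dual lattice
$L_\pen^\#$ is also stable. Let $r\geq0$ be minimal with
$\pen^rL_\pen^\#\subset L_\pen$. If $r\geq2$, then
$L_\pen+\pen^{r-1}L_\pen^\#$ is stable, integral and larger than $L_\pen$. So
$r\leq1$, and a Jordan splitting has the form $L_\pen=A\perp A'$, with $A$
unimodular and $A'$ modular of scale $\pen$. If $\rk A\geq(n+1)/2$, we keep
this lattice. Otherwise we replace it by $\pen L_\pen^\#=A'\perp\pen A$.

These local lattices define $L$. Property (2) holds because $L_\pen$ is
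$B_\pen$-stable.
\end{proof}

By Lemma \ref{lem:field}(a), choose a totally positive $m\in2\sen$ with
\begin{equation}\label{eq:m}
\Nm m\leq6^dD\Nm\sen.
\end{equation}
For any lattice $L'\subset V$ and totally positive $m'$, put
\[
\Hc(L',m')=\{x^\perp:\ x\in L',\ q(x)=m'\}.
\]
This is a locally finite family of hyperplanes. Each of them comes from
exactly two vectors $\pm x$. Let $w_0$ be the indicator function of
$\Hc(L,m)$.

We have $w_0\neq0$. Indeed, a modular lattice of rank at least $5$ splits off
a hyperbolic plane \cite[92:1, 93:18]{omeara}. So $U_\pen$ represents every
element of $2\sen_\pen$, and $L$ represents $m$ at every prime. Since $V$ is
indefinite, the Hasse--Minkowski theorem and strong approximation
\cite[104:3]{omeara} show that $L$ represents $m$.

Let $\Gamma_0$ be the kernel of \eqref{eq:mu}. Its elements have lifts in
$O(V)$, and these preserve $L$ by Lemma \ref{lem:lattice}(2). So $w_0$ is
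$\Gamma_0$-invariant.

\paragraph{The density from Siegel's formula.}
Give $V_\infty=V\otimes_\QQ\RR$ the Lebesgue measure defined by orthonormal
bases at the real places. Let $\omega=dx/dq$ be the induced measure on
$Q_\infty=\{x\in V_\infty:q(x)=m\}$. Push the probability Haar measure of
$L_\pen$ forward by $q$, and let $\delta_\pen$ be its density at $m$ with
respect to the probability Haar measure of $\sen_\pen$. Put
\[
\kappa=\frac{\covol\sen}{\covol L}\prod_\pen\delta_\pen.
\]
Let $\Lambda$ be the stabilizer of $L$ in $\Spin(V)$. We need Siegel's theorem
in its mean value form \cite{weil,ono}. For a bounded measurable function $f$
of compact support on $Q_\infty$, it states that
\begin{equation}\label{eq:siegel}
\int_{\Lambda\backslash\Spin(V_\infty)}\ \sum_{x\in L,\ q(x)=m}f(g^{-1}x)\,dg
=\kappa\int_{Q_\infty}f\,\omega,
\end{equation}
where $dg$ is the invariant probability measure.

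We recall why no average over the genus occurs. The group $\Spin(V)$ acts on
the quadric $q=m$, transitively on both rational and adelic points. The
stabilizer is again a spin group, and both groups have Tamagawa number $1$.
Unfolding gives the adelic mean value formula. Strong approximation
\cite[Thm.~7.12]{PR} reduces it to \eqref{eq:siegel}.

Let $s_k$ be the volume of the unit sphere $S^k$. For $i\geq2$, the $i$th
factor of $Q_\infty$ is a sphere of measure
$\frac12s_n(\sigma_im)^{(n-1)/2}$. The first factor is parametrized by
$\sqrt{\sigma_1m}\,(\theta\cosh t;\sinh t)$, with $\theta\in S^{n-1}$ and
$t\in\RR$. Its measure is
\[
\tfrac12(\sigma_1m)^{(n-1)/2}\cosh^{n-1}t\,dt\,d\theta,
\]
and $|t|$ is the distance from $o$ to $x^\perp$. Take for $f$ the indicator
function of $|t|\leq1$. Then the sum in \eqref{eq:siegel} is twice the number
of walls within distance $1$ of $go$. Comparison with \eqref{eq:unfold} gives
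\begin{equation}\label{eq:density}
\rho(w_0)=2^{-d-1}\,s_{n-1}\,s_n^{d-1}\,(\Nm m)^{(n-1)/2}\,\kappa.
\end{equation}

\begin{ex}
The derivation of \eqref{eq:density} does not need $n$ to be large, so we can
test the normalization. For $L=II_{9,1}$ and $m=2$ we have
$\kappa=2/\zeta(5)$, and so $\rho=256\pi^4/(105\,\zeta(5))$. Directly, $\rho$
is half the ratio of the volumes of two Coxeter simplices, of dimensions $8$
and $9$. These volumes are $\pi^4/4572288000$ and $\zeta(5)/22295347200$
\cite{JKRT}, which gives the same value.
\end{ex}

\begin{lem}\label{lem:local}
$\prod_\pen\delta_\pen\leq(2\zeta(2))^d$.
\end{lem}

\begin{proof}
Fix $\pen$ and rescale $b$ so that $\sen_\pen=\Oc_\pen$. Let $\psi$ be an
additive character of $F_\pen$ with conductor $\Oc_\pen$, and put
$r=\rk U_\pen\geq6$. We integrate with respect to probability measures. For
$t\in F_\pen/\Oc_\pen$,
\[
\Bigl|\int_{L_\pen}\psi(tq(x))\,dx\Bigr|^2\leq
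\Bigl|\iint_{U_\pen\times U_\pen}\psi\bigl(tq(y)+2t\,b(x,y)\bigr)\,dx\,dy\Bigr|
\leq\min(1,|2t|_\pen^{-r}).
\]
The last step holds because the integral in $x$ vanishes unless
$2ty\in U_\pen$. For $j\geq0$ there are $|2|_\pen^{-1}(\Nm\pen)^j$ classes $t$
with $|2t|_\pen\leq(\Nm\pen)^j$. Fourier inversion therefore gives
\[
\delta_\pen\leq|2|_\pen^{-1}\sum_{j\geq0}(\Nm\pen)^{j(1-r/2)}
\leq|2|_\pen^{-1}\bigl(1-(\Nm\pen)^{-2}\bigr)^{-1}.
\]
The product of these bounds is $2^d\zeta_F(2)\leq(2\zeta(2))^d$.
\end{proof}

By Lemma \ref{lem:lattice}(1),
\[
\covol L=(D\Nm\sen)^{(n+1)/2}\prod_\pen(\Nm\pen)^{\rk U'_\pen/2}.
\]
Also $s_n/s_{n-1}\leq\sqrt{2\pi/(n-1)}<1$. Substitute these facts, together
with \eqref{eq:m} and Lemma \ref{lem:local}, into \eqref{eq:density}. The
powers of $\Nm\sen$ cancel, and we get
\begin{equation}\label{eq:bound}
\rho(w_0)\leq\frac{\beta_n^{\,d}}{2\sqrt D}
\prod_{U'_\pen\neq0}(\Nm\pen)^{-1/2},
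\qquad\beta_n=\zeta(2)\,6^{(n-1)/2}s_{n-1}.
\end{equation}

\paragraph{Similitudes of the first kind.}
Call $\pen$ \emph{good} if it does not divide $2$ and $U'_\pen=0$. Let
$\Sigma$ be the finite set of the other primes. Let $\Gamma_1\subset\Gamma$
consist of the elements whose multiplier has even valuation at every good
prime. By Lemma \ref{lem:field}(b),
\[
[\Gamma_1:\Gamma_0]\leq2^{|\Sigma|}\cdot2^{d+1}\sqrt D.
\]
At most $d$ primes divide $2$, and at most $d$ primes have norm $3$. Every
other prime satisfies $2(\Nm\pen)^{-1/2}\leq1$. Hence
\[
2^{|\Sigma|}\prod_{U'_\pen\neq0}(\Nm\pen)^{-1/2}\leq(4/\sqrt3)^d.
\]
Consider the $\Gamma_1$-invariant wall system
$w_1=\sum_{\gamma\in\Gamma_1/\Gamma_0}\gamma w_0$. By \eqref{eq:bound},
\[
\rho(w_1)\leq\bigl(8\beta_n/\sqrt3\bigr)^d.
\]
For $n=110$ we have
\[
\frac{8\beta_{110}}{\sqrt3}
=\frac{16\,\zeta(2)}{\sqrt{18}}\cdot\frac{(6\pi)^{55}}{54!}<0.38.
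\]
Moreover $\beta_{n+1}/\beta_n\leq\sqrt{12\pi/(n-1)}<1$ for $n\geq110$. So
$\rho(w_1)<1/2$, and Proposition \ref{prop:sparse} gives
\begin{equation}\label{eq:w1}
[w_1]\neq0.
\end{equation}

\paragraph{Similitudes of the second kind.}
It remains to sum over $\Gamma/\Gamma_1$. This quotient can be arbitrarily
large, so the sum need not be sparse. We show instead that its terms cannot
cancel. For a subset $A\subset\Gamma/\Gamma_1$, put
$w_A=\sum_{\gamma\in A}\gamma w_1$.

\begin{lem}\label{lem:ihara}
If $A$ is nonempty, then $[w_A]\neq0$.
\end{lem}

\begin{proof}
We use induction on $|A|$. The case $|A|=1$ follows from \eqref{eq:w1}. If
$|A|\geq2$, there is a good prime $\pen$ at which the parity of the valuation
of $\mu$ is not constant on $A$. Split $A=A_0\sqcup A_1$ according to this
parity. By induction $[w_{A_0}]\neq0$.

Each $w_{A_i}$ is a finite sum of indicator functions of families
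$\Hc(\tilde\gamma L,\mu(\tilde\gamma)m)$, where the valuation of
$\mu(\tilde\gamma)$ at $\pen$ has parity $i$. By Lemma
\ref{lem:lattice}(2), all the lattices $\tilde\gamma L_\pen$ that occur in
$w_{A_i}$ are homothetic to a single modular lattice $M_i\subset V_\pen$. The
scales of $M_0$ and $M_1$ have valuations of different parity. So $M_0$ and
$M_1$ are not homothetic.

Let $\Lambda_i\subset\Spin(V)$ be the common stabilizer of the lattices
$\tilde\gamma L$ that occur in $w_{A_i}$. Its image in $G$ is a lattice
preserving $w_{A_i}$. By strong approximation, $\Lambda_i$ is dense in the
stabilizer $K_i$ of $M_i$ in $\Spin(V_\pen)$. Since $\pen$ is odd and $M_i$ is
modular, $K_i$ maps onto the spin group of $M_i/\pen M_i$, which acts
irreducibly on that space. By Nakayama's lemma, every $K_i$-stable lattice is
homothetic to $M_i$.

Let $\Delta$ be generated by $\Lambda_0$ and $\Lambda_1$. We claim that its
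image in $G$ is not discrete. Otherwise $\Lambda_0$ would have finite index in
$\Delta$, and $\Delta$ would preserve a lattice in $V_\pen$. That lattice
would be stable under both $K_0$ and $K_1$. It would then be homothetic to
both $M_0$ and $M_1$, which is impossible.

Now suppose that $[w_A]=0$. Then $[w_{A_0}]=-[w_{A_1}]$ is fixed by both
$\Lambda_0$ and $\Lambda_1$, hence by $\Delta$. Lemma \ref{lem:dense} gives
$[w_{A_0}]=0$, a contradiction.
\end{proof}

Take $A=\Gamma/\Gamma_1$. The wall system $w_A$ is $\Gamma$-invariant, and its
class is nonzero by Lemma \ref{lem:ihara}. By Lemma \ref{lem:H1} it defines a
nonzero element of $H^1(\Gamma,E_\ell)$. This proves Theorem \ref{thm:main}.
\qed

\end{document}
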